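\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[parfill]{parskip}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hol}{hol}

\title{Twisted Cohomology of Rational Line Arrangements Comes from Pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A basic problem on line arrangements is whether maps to curves account for the first cohomology of every rank one local system on the complement, and in particular for the monodromy of the Milnor fiber. We prove that they do for every arrangement defined over $\QQ$, and for every arrangement with connected realization space. For an arbitrary arrangement, a character of order $m$ can be an exception only if every field of definition contains $2\cos(2\pi/m)$. The proof compares the cohomology ring of a cyclic cover with that of a Galois conjugate. As an application, we obtain a combinatorial formula for the twisted first Betti number at all torsion characters whose order has no prime factor below an explicit bound.
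\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider $d$ distinct lines $l_i=\{L_i=0\}$ in $\CC\PP^2$. We write $\calA=\{l_1,\dots,l_d\}$ for the arrangement, $U$ for its complement and $\gamma_i$ for a meridian of $l_i$. A character $\rho\colon\pi_1(U)\to\CC^\times$ defines a rank one local system, whose first cohomology is denoted by $H^1(U,\rho)$. The characters with $H^1(U,\rho)\neq0$ form the characteristic variety $V_1(U)$. When $\rho(\gamma_1)=\dots=\rho(\gamma_d)$, these groups are the monodromy eigenspaces in the first cohomology of the Milnor fiber $F=\{\prod_iL_i=1\}\subset\CC^3$.

The main source of twisted cohomology is the following. By a \textbf{pencil} we mean a dominant morphism $\phi\colon U\to\CC\PP^1$ with connected general fiber $U_t$, up to automorphisms of $\CC\PP^1$. The image of $\pi_1(U_t)$ is normal in $\pi_1(U)$. The quotient $G_\phi$ is the orbifold fundamental group of $\phi(U)$, with orbifold points at the multiple fibers. If $\rho$ is trivial on $\pi_1(U_t)$, we put
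\[
H^1(U,\rho)_\phi=\ker\bigl(H^1(U,\rho)\to H^1(U_t,\CC)\bigr)\simeq H^1(G_\phi,\rho),
\]
and otherwise we put $H^1(U,\rho)_\phi=0$. Elements of these subspaces are called \textbf{pencil classes}.

\begin{ques}\label{ques:pencil}
For which arrangements is $H^1(U,\rho)$ spanned by pencil classes for every $\rho$?
\end{ques}

Much of what is known about the combinatorial nature of $V_1(U)$ and of $H^1(F,\CC)$ passes through pencils. Examples are the description of the components of $V_1(U)$ through the identity \cite{Ara,CS,LY,FY} and the theorem of Papadima and Suciu \cite{PS} on arrangements with double and triple points. By the work of Arapura \cite{Ara}, completed by Artal Bartolo, Cogolludo-Agust\'in and Matei \cite{ACM}, pencils account for all characters of infinite order. The difficulty lies in the isolated torsion points, to which these theorems do not apply.

For the orders $2,3,4,6$, holomorphic forms on the associated cyclic cover give rise to pencils; see Cogolludo-Agust\'in--Libgober \cite{CL} and Artal Bartolo--Cogolludo-Agust\'in--Libgober \cite{ACL1}. For other orders this can fail: in \cite{ACL2} a cyclic cover of the plane is itself birational to the Jacobian of a curve of genus two. Forms with logarithmic poles are a second source of isolated points, studied for line arrangements by Artal Bartolo \cite{Art}. They already give a negative answer to Question \ref{ques:pencil} for an arrangement of nine lines (Proposition \ref{prop:example}).

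We show that all exceptions have an arithmetic cause. Let $\calR$ be the \textbf{realization space} of $\calA$. It consists of the ordered $d$-tuples of linear forms that define distinct lines with the same concurrent triples as $\calA$. This variety is defined over $\QQ$, so $\Aut(\CC)$ permutes its connected components. The stabilizer of the component containing $(L_1,\dots,L_d)$ is $\Aut(\CC/K_\calA)$ for a number field $K_\calA$. This field is contained in every subfield of $\CC$ over which all the $L_i$ can be defined, and it equals $\QQ$ if $\calR$ is connected. Our main result is the following criterion.

\begin{thm}\label{thm:main}
Let $\rho$ have finite order $m\geq2$, and let $\zeta=\exp(2\pi\sqrt{-1}/m)$. Assume that $H^1(U,\rho)\neq0$.
\begin{enumerate}
\item If $\zeta+\zeta^{-1}\notin K_\calA$, then there is exactly one pencil $\phi$ with $H^1(U,\rho)_\phi\neq0$, and $H^1(U,\rho)=H^1(U,\rho)_\phi$.
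\item If $m=2$, or if $m\in\{3,4,6\}$ and $\zeta\notin K_\calA$, then $H^1(U,\rho)$ is spanned by pencil classes.
\end{enumerate}
\end{thm}

When $K_\calA=\QQ$ the two cases cover all orders, and we obtain the following answer to Question \ref{ques:pencil}.

\begin{thm}[=Theorem \ref{thm:rational}]\label{thm:rational intro}
Suppose that the lines of $\calA$ are defined over $\QQ$, or that the realization space of $\calA$ is connected. Then $H^1(U,\rho)$ is spanned by pencil classes for every character $\rho$.
\end{thm}

Conversely, an exceptional character forces the realization space to have many components.

\begin{cor}[=Corollary \ref{cor:components}]
If $H^1(U,\rho)$ is not spanned by pencil classes, then $\rho$ has finite order $m\geq3$ and $\calR$ has at least $\max\{2,\varphi(m)/2\}$ connected components, where $\varphi$ is Euler's function.
\end{cor}

Theorem \ref{thm:main} also leads to combinatorial formulas. Let $\calT$ be the set of positive dimensional components of $V_1(U)$ through the identity. These subtori are determined by the intersection lattice \cite{CS,LY}.

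\begin{thm}[=Theorem \ref{thm:formula}]
Let $\calA$ be any line arrangement and let $\rho$ have finite order $m>1$. If every prime factor of $m$ exceeds both $d+1$ and $2[K_\calA:\QQ]+1$, then
\[
\dim H^1(U,\rho)=\sum_{T\in\calT,\ \rho\in T}(\dim T-1).
\]
\end{thm}

Our starting point is the work of Xie, Yu and Zheng \cite{XYZ}, who proved that the monodromy eigenvalues on $H^1(F,\CC)$ have order at most five unless all lines are concurrent. They apply the Hodge index theorem to the class $\alpha\wedge\overline\alpha$ of a holomorphic eigenform $\alpha$. We use another property of this class: it is a combination of divisor classes that are labeled by the intersection lattice. Galois conjugation therefore preserves it up to a scalar, while it moves $\alpha$ to another eigenspace. This produces a second form whose wedge product with $\alpha$ vanishes, and hence a pencil. Cohomology rings of conjugate varieties were compared for a different purpose by Charles \cite{Cha}. For the logarithmic part we use the invariant of Artal Bartolo, Florens and Guerville-Ball\'e \cite{AFG}, whose behavior under conjugation was exploited in \cite{GB}.

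We do not decide whether $V_1(U)$ or $b_1(F)$ is combinatorial in general. Nor do we exclude Milnor monodromy of order five, which is the case of the vanishing conjecture of \cite{PS} left open in \cite{XYZ}. When $\sqrt5\notin K_\calA$, Corollary \ref{cor:milnor} reduces that case to a question about pencils.

\section{Galois symmetry of compactified cyclic covers}\label{sec:covers}

In this section and the next, $\rho$ has order $m\geq2$ and $\zeta=\exp(2\pi\sqrt{-1}/m)$. Choose integers $n_i$ with $\rho(\gamma_i)=\zeta^{n_i}$ and $\sum_in_i=0$. The connected cover of $U$ with fundamental group $\ker\rho$, and its deck transformation, are
\[
X=\Bigl\{(x,w)\in U\times\CC^\times\ \Big|\ w^m=\prod_{i=1}^dL_i(x)^{n_i}\Bigr\},\qquad h(x,w)=(x,\zeta w).
\]
A subscript $\lambda$ denotes the $\lambda$-eigenspace of $h^*$. We fix the convention for local systems so that $H^1(U,\rho)=H^1(X)_\zeta$. Cohomology has complex coefficients unless others are shown.

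Blowing up the points that lie on at least three lines gives a surface $Y\supset U$ with boundary $\calB=Y\setminus U$. The components of $\calB$ are smooth rational curves. Two of them meet in at most one point, transversally, and their classes span $H^2(Y)$. Let $\overline S$ be the normalization of $Y$ in $\CC(X)$. Locally it is the normalization of $w^m=x^ry^s$. Hence it has only cyclic quotient singularities, and they lie over crossings of $\calB$. Let $S$ be its minimal resolution, which replaces each singular point by a chain of rational curves joining the two boundary branches \cite[III.5]{BHPV}. The automorphism $h$ extends to $S$, and $Z=S\setminus X$ has simple normal crossings. We write $f\colon S\to Y$ for the projection.

Following \cite{Art}, we call a component $D$ of $\calB$ \textbf{inner} if $\rho$ is trivial on the meridians of $D$ and of all components meeting $D$. Let $\calB_0$ be the union of the inner components. The map $f$ is \'etale over a neighborhood of $\calB_0$. So the preimage of an inner component consists of $m$ disjoint copies of it, permuted cyclically by $h$.

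Let $c$ be a closed walk in the dual graph of $\calB_0$. Its lift starting at a component $C$ of $Z$ ends at $h^r(C)$ for some $r\in\ZZ/m$, which does not depend on the lift. We call $\hol(c)=r$ the \textbf{holonomy} of $c$; this is the invariant of \cite{AFG}. Finally, let $W$ be the space of $\CC$-divisors $R$ supported on $f^{-1}(\calB_0)$ such that $h^*R=\zeta R$ and $[R]=0$ in $H^2(S)$.

\begin{lem}\label{lem:cohomology}
\begin{enumerate}
\item We have $H^1(S)_1=0$, and $H^2(S)_1$ is spanned by the sums of the $h$-orbits of components of $Z$. In particular, $S$ has no nonzero invariant holomorphic $2$-form.
\item Taking residues gives an exact sequence
\[
0\longrightarrow H^1(S)_\zeta\longrightarrow H^1(X)_\zeta\longrightarrow W\longrightarrow0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Since $\overline S/\langle h\rangle=Y$, we have $H^*(\overline S)_1=H^*(Y)$. Resolving quotient singularities leaves $H^1$ unchanged and adds the classes of the exceptional curves to $H^2$. This proves (1).

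For (2), take $\zeta$-eigenspaces in the Gysin sequence
\[
0\longrightarrow H^1(S)\longrightarrow H^1(X)\longrightarrow\bigoplus_{C\subset Z}\CC\cdot C\longrightarrow H^2(S).
\]
As $\zeta$ is primitive, a component with nontrivial stabilizer has coefficient zero in every divisor $R$ with $h^*R=\zeta R$. Consider a point of $\overline S$ lying over a component of $\calB$ with nontrivial monodromy. Its stabilizer is nontrivial. The preimage of each local branch of $\calB$ is irreducible near this point, so the stabilizer preserves the boundary branches through the point. It then also preserves each curve in the chain that resolves it. Every component of $Z$ outside $f^{-1}(\calB_0)$ arises in this way, so $R$ is supported on $f^{-1}(\calB_0)$.
\end{proof}

The field $K_\calA$ enters the proof only through the next statement.

\begin{prop}\label{prop:galois}
Let $\sigma\in\Aut(\CC/K_\calA)$ and write $\sigma(\zeta)=\zeta^a$.
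\begin{enumerate}
\item The graded $\CC$-algebra $H^*(S)$ has an automorphism $\Phi$ that acts on $H^2(S)_1$ as a nonzero scalar and satisfies $\Phi\circ h^*=(h^*)^a\circ\Phi$.
\item We have $(a-1)\hol(c)=0$ for every closed walk $c$ in the dual graph of $\calB_0$.
\end{enumerate}
\end{prop}

\begin{proof}
We label an $h$-orbit of components of $Z$ as follows. If it dominates a component of $\calB$, the label is that component. Otherwise the label is a crossing of $\calB$ together with a position in the resolution chain, counted from a chosen branch. The set of labels depends only on the intersection lattice, on $m$ and on the $n_i$.

Apply $\sigma$ to the coefficients of the $L_i$, and let $(S',Z',h')$ be constructed from the resulting arrangement with the same $m$ and $n_i$. Blowing up, normalization and minimal resolution commute with base change by $\sigma$. Thus $S'=S^\sigma$, and $C\mapsto C^\sigma$ preserves labels and incidences. The conjugate $h^\sigma$ multiplies $w$ by $\sigma(\zeta)$, so
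\[
h^\sigma=(h')^a.
\]
It follows that the holonomy of a closed walk $c$ on $S'$ is $a\hol(c)$.

By Grothendieck's comparison theorem \cite{Gro}, base change in algebraic de Rham cohomology gives a $\sigma$-linear ring isomorphism $H^*(S)\to H^*(S')$. It intertwines $h^*$ and $(h^\sigma)^*$, and it sends $2\pi\sqrt{-1}\,[C]$ to $2\pi\sqrt{-1}\,[C^\sigma]$ for every curve $C$. Compose it with the map $1\otimes\sigma^{-1}$ of $H^*(S',\QQ)\otimes\CC$. The result is a $\CC$-linear ring isomorphism $\Psi$ with
\[
\Psi\circ h^*=(h'^*)^a\circ\Psi,\qquad \Psi[C]=\kappa\,[C^\sigma],\qquad \kappa=\frac{\sigma^{-1}(2\pi\sqrt{-1})}{2\pi\sqrt{-1}}.
\]

Since $\sigma$ fixes $K_\calA$, the two tuples of linear forms lie in the same connected component of $\calR$. Join them by a chain of images of smooth connected curves. Over each such curve the multiple points form disjoint sections, so the pairs $(Y,\calB)$ form a smooth family with relative normal crossings. The local equations $w^m=x^ry^s$ of the cover do not involve the parameter. Hence the normalizations and their minimal resolutions form a smooth proper family with a fiberwise action of $h$, in which the configuration of boundary components is locally constant.

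The holonomy is therefore constant along the chain, which proves (2). Parallel transport gives a ring isomorphism $P\colon H^*(S')\to H^*(S)$ that intertwines $h'^*$ and $h^*$ and matches orbit sums with equal labels. Put $\Phi=P\circ\Psi$. It multiplies every orbit sum by $\kappa$, so (1) follows from Lemma \ref{lem:cohomology}(1).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first explain how to recognize pencil classes on the cover $X$. We will use that a dominant morphism of smooth connected curves is injective on $H^1$.

\begin{lem}\label{lem:descent}
Let $\psi\colon X\to C$ be a dominant morphism to a smooth curve, equivariant for an action of $h$ on $C$, and suppose $H^1(C)_\zeta\neq0$. Then $\psi^*H^1(C)_\zeta\subset H^1(U,\rho)_\phi$ for some pencil $\phi$. If moreover $\psi^*H^1(C)_\zeta=H^1(X)_\zeta$, then $H^1(U,\rho)_{\phi'}=0$ for every pencil $\phi'\neq\phi$.
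\end{lem}

\begin{proof}
Replace $C$ by its normalization in the algebraic closure of $\CC(C)$ in $\CC(X)$. The hypotheses are preserved, and the general fiber of $\psi$ is now irreducible. Since $\zeta$ is an eigenvalue on $H^1(C)$, the action of $h$ on $C$ has order $m$.

The curve $C/\langle h\rangle$ is dominated by $U$, so it is an open subset of $\CC\PP^1$. Let $\phi\colon U\to\CC\PP^1$ be the induced map. The preimage in $X$ of a general fiber $U_t$ consists of $m$ disjoint fibers of $\psi$, permuted cyclically. Hence $U_t$ is connected, $\rho$ is trivial on it, and classes pulled back from $C$ vanish on it.

If $\phi'\neq\phi$, then a component of the preimage of a general fiber of $\phi'$ dominates $C$. No nonzero class from $C$ vanishes on this component.
\end{proof}

A \textbf{fibration} is a morphism with connected fibers from $S$ onto a smooth projective curve. We call it \textbf{invariant} if $h$ permutes its fibers. If a nonzero holomorphic $1$-form is pulled back by a fibration, then the irreducible curves on which it restricts to zero are exactly the components of fibers. So the form determines the fibration, and the fibration is invariant if the form is an eigenform.

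\begin{lem}\label{lem:vertical}
Let $\psi\colon S\to C$ be an invariant fibration that contracts all components of $f^{-1}(\calB_0)$, and put $C^\circ=\psi(X)$. Then
\[
H^1(X)_\zeta=H^1(S)_\zeta+\psi^*H^1(C^\circ)_\zeta.
\]
The contraction hypothesis holds whenever $C$ has positive genus.
\end{lem}

\begin{proof}
Let $R\in W$. Its real and imaginary parts are vertical and numerically trivial. By Zariski's lemma \cite[III.8.2]{BHPV}, $R=\psi^*\delta$ for a $\CC$-divisor $\delta$ of degree zero, and $h^*\delta=\zeta\delta$. The fibers over the support of $\delta$ lie in $Z$, so $\delta$ is supported on $C\setminus C^\circ$. Thus $\delta$ is the residue of a class in $H^1(C^\circ)_\zeta$, whose pullback has residue $R$. Now apply Lemma \ref{lem:cohomology}(2). The last assertion holds because the components of $f^{-1}(\calB_0)$ are rational.
\end{proof}

The first part of the next lemma is the central step. The remaining parts follow known arguments; compare \cite{CL,ACL1}.

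\begin{lem}\label{lem:compact}
Suppose $H^1(S)_\zeta\neq0$.
\begin{enumerate}
\item If $\zeta+\zeta^{-1}\notin K_\calA$, then $H^1(S)_\zeta=\psi^*H^1(C)_\zeta$ for one invariant fibration $\psi\colon S\to C$.
\item The same conclusion holds if $m=2$.
\item If $m\in\{3,4,6\}$, then $H^1(S)_\zeta$ is a sum of subspaces $\psi^*H^1(C)_\zeta$ for invariant fibrations $\psi\colon S\to C$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $V_\pm=H^0(S,\Omega^1_S)_{\zeta^{\pm1}}$, so that $H^1(S)_\zeta=V_+\oplus\overline{V_-}$. Lemma \ref{lem:cohomology}(1) gives
\begin{equation}\label{eq:wedge}
V_+\wedge V_-=0.
\end{equation}
We use the Castelnuovo--de Franchis theorem \cite[IV.5.1]{BHPV}: two linearly independent holomorphic $1$-forms with zero wedge product are pulled back by one fibration.

(1) Choose $\sigma\in\Aut(\CC/K_\calA)$ moving $\zeta+\zeta^{-1}$, and let $a$ and $\Phi$ be as in Proposition \ref{prop:galois}. Let $b$ be the inverse of $a$ modulo $m$. Then $b\not\equiv\pm1\pmod m$, and $\Phi$ maps the $\zeta^{\pm1}$-eigenspace to the $\zeta^{\pm b}$-eigenspace.

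Let $\alpha$ be a nonzero element of $V_+$ or of $V_-$. The real $(1,1)$-class $\eta=[\sqrt{-1}\,\alpha\wedge\overline\alpha]$ is invariant under $h^*$, so $\Phi(\eta)$ is a nonzero multiple of $\eta$. Applying $\Phi$ to the relation $\eta\cup\alpha=0$, we get
\[
\eta\cup\Phi(\alpha)=0.
\]
Write $\Phi(\alpha)=\beta_1+\overline{\beta_2}$ with $\beta_1,\beta_2$ holomorphic. Separating Hodge types and conjugating gives $\eta\cup\beta_1=\eta\cup\beta_2=0$. At least one of the two forms is nonzero; call it $\beta$. Then
\[
\int_S(\alpha\wedge\beta)\wedge\overline{(\alpha\wedge\beta)}=0,
\]
so $\alpha\wedge\beta=0$. The form $\beta$ has eigenvalue $\zeta^b$ or $\zeta^{-b}$, and neither equals $\zeta^{\pm1}$. Hence $\alpha$ and $\beta$ are linearly independent, and $\alpha$ is pulled back by a fibration.

A fibration is determined by the class of its fibers, so there are only countably many. A finite dimensional complex vector space is not a countable union of proper subspaces. Thus each nonzero space $V_\pm$ is pulled back by a single fibration, which is invariant. If both spaces are nonzero, their fibrations coincide by \eqref{eq:wedge}.

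(2) Here $V_+=V_-=H^0(S,\Omega_S^1)$. By \eqref{eq:wedge} the Albanese image of $S$ is a curve, and we take the Stein factorization of the Albanese map.

(3) If $V_+$ and $V_-$ are both nonzero, then \eqref{eq:wedge} and the Castelnuovo--de Franchis theorem show that one fibration pulls back both. Otherwise $H^1(S)_\zeta$ or its complex conjugate consists of holomorphic forms. This eigenspace is defined over $\QQ(\zeta)$, so it has a basis of forms with periods in the lattice $\ZZ[\zeta]\subset\CC$. Integrating a basis element gives a nonconstant map $S\to\CC/\ZZ[\zeta]$. Its Stein factorization is an invariant fibration that pulls back this element.
\end{proof}

We next determine the space $W$ of residues.

\begin{lem}\label{lem:residues}
Suppose $\zeta\notin K_\calA$. Then $\dim W$ is the number of connected components of $\calB_0$ that are not negative definite and have trivial holonomy. If $W\neq0$, some invariant fibration contracts all components of $f^{-1}(\calB_0)$.
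\end{lem}

\begin{proof}
We have $m\geq3$. Choose $\sigma\in\Aut(\CC/K_\calA)$ with $\sigma(\zeta)\neq\zeta$. By Proposition \ref{prop:galois}(2), all holonomies lie in a proper subgroup of $\ZZ/m$.

Let $\calD$ be a connected component of $\calB_0$. Then $f^{-1}(\calD)$ is disconnected, and $h$ permutes its connected components transitively. A divisor of positive square supported on $\calD$ would pull back to a sum of at least two disjoint divisors of positive square. The Hodge index theorem forbids this, so $\calD$ is negative semidefinite.

Suppose that $R=\sum r_CC\in W$ is nonzero over $\calD$. For a component $D\subset\calD$ put $r_D=|r_C|$, where $C$ is any component over $D$. The equation $R\cdot C=0$ reads
\begin{equation}\label{eq:balance}
-D^2\,r_C=\sum_{C'}r_{C'},
\end{equation}
where $C'$ runs over the other components of $f^{-1}(\calD)$ that meet $C$. There is one such $C'$ over each neighbor of $D$ in $\calD$. By the triangle inequality, $N=\sum_{D\subset\calD}r_DD$ satisfies $N\cdot D\geq0$ for all $D\subset\calD$. Hence $N^2\geq0$. Semidefiniteness now gives $N\cdot D=0$ for all $D\subset\calD$, and connectedness gives $r_D>0$. So the triangle inequality in \eqref{eq:balance} is always an equality, and the argument of $r_C$ is constant on each connected component of $f^{-1}(\calD)$. As $r_{h(C)}=\zeta r_C$, the holonomy of $\calD$ is trivial. Also $\calD$ is not negative definite, since $N^2=0$.

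Conversely, let $\calD$ have trivial holonomy and not be negative definite. Being connected and semidefinite, it is the support of an effective divisor $N$ with $N^2=0$. Then $f^*N=N_1+\dots+N_m$, where the $N_j$ are connected, pairwise disjoint and of square zero. By the Hodge index theorem their classes are proportional. A theorem of Totaro \cite[Theorem 2.1]{Tot} states that three or more pairwise disjoint connected effective divisors with proportional classes on a smooth projective variety are rational multiples of fibers of a morphism with connected fibers onto a curve. Let $\psi$ be this fibration.

Since $h$ permutes the $N_j$, the fibration $\psi$ is invariant. Every component of $f^{-1}(\calB_0)$ is contained in $N_1$ or disjoint from it, so $\psi$ contracts it. By Zariski's lemma, the part of an element of $W$ lying over $\calD$ is a combination of $N_1,\dots,N_m$. The combinations with eigenvalue $\zeta$ form a line. This line lies in $W$, because $h^*$ fixes the class of a fiber. The formula for $\dim W$ follows.
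\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) If $H^1(S)_\zeta\neq0$, take the fibration $\psi$ of Lemma \ref{lem:compact}(1). Its base has positive genus. If $H^1(S)_\zeta=0$, then $W\neq0$; since $\zeta\notin K_\calA$, we can take the fibration of Lemma \ref{lem:residues}. In both cases Lemma \ref{lem:vertical} gives
\begin{equation}\label{eq:single}
H^1(X)_\zeta=\psi^*H^1(C^\circ)_\zeta,
\end{equation}
and Lemma \ref{lem:descent} completes the proof.

(2) Suppose first that $H^1(S)_\zeta\neq0$. By Lemmas \ref{lem:compact} and \ref{lem:descent}, this space is spanned by pencil classes. Applying Lemma \ref{lem:vertical} to one of the fibrations involved, we see that so is $H^1(X)_\zeta$. If $H^1(S)_\zeta=0$ and $m\geq3$, we use Lemma \ref{lem:residues} as in (1).

There remains the case $m=2$ and $H^1(S)_{-1}=0$. Then $H^1(S)=0$, so every numerically trivial divisor has a principal multiple. The space $W$ is defined over $\QQ$. It therefore has a basis of divisors $\operatorname{div}(u)$, where $u$ is a unit on $X$. The function $u\cdot h^*u$ is constant, and we rescale $u$ so that it equals $1$. Now $u\colon X\to\CC^\times$ is equivariant for the inversion of $\CC^\times$. By Lemma \ref{lem:descent}, $du/u$ is a pencil class. These classes span $H^1(X)_{-1}\simeq W$.
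\end{proof}

\section{Applications}\label{sec:applications}

We now allow characters of any order.

\begin{thm}[=Theorem \ref{thm:rational intro}]\label{thm:rational}
If $K_\calA=\QQ$, then $H^1(U,\rho)$ is spanned by pencil classes for every character $\rho$. This applies when the lines of $\calA$ are defined over $\QQ$, and when $\calR$ is connected.
\end{thm}

\begin{proof}
For the trivial character, the forms $d\log(L_i/L_j)$ span $H^1(U)$ and come from the pencils $L_i/L_j$. If $\rho$ has finite order $m\geq2$, Theorem \ref{thm:main} applies, because $\zeta+\zeta^{-1}$ is rational only for $m\in\{2,3,4,6\}$.

Let $\rho$ have infinite order, with $k=\dim H^1(U,\rho)>0$. By \cite[Theorem 1]{ACM}, every irreducible component of the locus $\{\dim H^1\geq k\}$ is either an isolated torsion point or the pullback of a component of the corresponding locus of an orbifold curve under a surjective orbifold morphism. So $\rho$ is the pullback of a character of an orbifold group $G$ with $\dim H^1(G,\rho)\geq k$. The image of $\pi_1(U)$ in $G$ has finite index. Hence $H^1(G,\rho)\to H^1(U,\rho)$ is injective, and therefore bijective. The Stein factorization of the morphism is the required pencil.
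\end{proof}

A hyperplane arrangement in $\CC\PP^n$, $n\geq3$, whose hyperplanes are defined over $\QQ$ has a generic plane section defined over $\QQ$. By Zariski's theorem the two complements have the same fundamental group. So in every dimension, $H^1(U,\rho)$ is spanned by classes pulled back from quotients of $\pi_1(U)$ that are orbifold fundamental groups of curves.

\begin{cor}\label{cor:components}
If $H^1(U,\rho)$ is not spanned by pencil classes, then $\rho$ has finite order $m\geq3$ and $\calR$ has at least $\max\{2,\varphi(m)/2\}$ connected components.
\end{cor}

\begin{proof}
The arguments above for the orders $1$, $2$ and $\infty$ make no assumption on $K_\calA$. For the other orders, Theorem \ref{thm:main} gives $\zeta+\zeta^{-1}\in K_\calA$, and even $\zeta\in K_\calA$ if $m\in\{3,4,6\}$. The orbit under $\Aut(\CC)$ of the component containing $\calA$ has $[K_\calA:\QQ]$ elements.
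\end{proof}

We turn to combinatorial formulas. By \cite{Ara}, the members of $\calT$ are the tori $T_\phi=\phi^*H^1(\phi(U),\CC^\times)$, where $\phi$ runs over the pencils that omit at least three points of $\CC\PP^1$. If $\phi$ omits $k$ points, then $\dim T_\phi=k-1$.

\begin{thm}\label{thm:formula}
Let $\rho$ have finite order $m>1$. If every prime factor of $m$ exceeds both $d+1$ and $2[K_\calA:\QQ]+1$, then
\[
\dim H^1(U,\rho)=\sum_{T\in\calT,\ \rho\in T}(\dim T-1).
\]
\end{thm}

\begin{proof}
If $\rho\in T_\phi\in\calT$, then $H^1(U,\rho)_\phi\neq0$. So we may assume $H^1(U,\rho)\neq0$. Let $p$ be the least prime factor of $m$. Since $\varphi(m)/2\geq(p-1)/2>[K_\calA:\QQ]$, Theorem \ref{thm:main}(1) applies. Let $\phi$ be its pencil.

Let $\Delta\subset\CC\PP^1$ consist of the points omitted by $\phi$ and the branch points of the cyclic cover $C^\circ\to\phi(U)$ in \eqref{eq:single}. Put $k=\#\Delta$. The $\zeta$-part of the Euler characteristic of $C^\circ$ is $2-k$. Hence $\dim H^1(U,\rho)=k-2$, and $k\geq3$. Since $X\to U$ is \'etale, the multiplicity of each component of the fiber of $\phi$ over a branch point is divisible by the ramification index. In particular it is at least $p$.

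Restrict $\phi$ to a general line $l$, and let $e$ be the degree of $l\to\CC\PP^1$. Let $g$ be the largest number of points of $l\cap U$ over a point of $\Delta$. Then $e\geq pg$. At most $d+kg$ points of $l$ lie over $\Delta$, so the Riemann--Hurwitz formula gives
\[
(k-2)pg+2\leq(k-2)e+2\leq d+kg.
\]
We have $(k-2)p-k\geq p-3>0$. So $g\geq1$ would imply $p\leq d+1$. Hence $g=0$, and $\phi$ omits all of $\Delta$. It follows that $\rho\in T_\phi\in\calT$ and $\dim H^1(U,\rho)=\dim T_\phi-1$. By the uniqueness of $\phi$, no other member of $\calT$ contains $\rho$.
\end{proof}

For real arrangements and odd orders, the lines with trivial monodromy contribute a combinatorial term. Let $U_\rho$ be the complement of the lines $l_i$ with $\rho(\gamma_i)\neq1$. Let $c(\rho)$ be the number of connected components of $\calB_0$ that are not negative definite. It depends only on the intersection lattice and on $\rho$.

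\begin{cor}\label{cor:real}
Let $\calA$ be a complexified real arrangement and let $\rho$ have odd order $m>1$. Then
\[
\dim H^1(U,\rho)=\dim H^1(U_\rho,\rho)+c(\rho).
\]
\end{cor}

\begin{proof}
Complex conjugation fixes $K_\calA$. Proposition \ref{prop:galois}(2) with $a=-1$ shows that all holonomies vanish. So $\dim W=c(\rho)$ by Lemma \ref{lem:residues}. The arrangement defining $U_\rho$ has no inner components, and $H^1(S)_\zeta$ is an equivariant birational invariant. The formula follows by applying Lemma \ref{lem:cohomology}(2) to both arrangements.
\end{proof}

For Milnor fibers, only one quadratic irrationality matters.

\begin{cor}\label{cor:milnor}
Suppose that the lines of $\calA$ are not all concurrent and that $\sqrt5\notin K_\calA$. Then every monodromy eigenspace of $H^1(F,\CC)$ is spanned by pencil classes. If an eigenvalue of order five occurs, its eigenspace comes from a single pencil.
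\end{cor}

\begin{proof}
By \cite{XYZ}, an eigenvalue has order $m\leq5$. The case $m=1$ was treated above. For $m>1$ every line has nontrivial monodromy, so $\calB_0$ is empty and $W=0$. Lemmas \ref{lem:compact} and \ref{lem:descent} settle $m=2,3,4$, and Theorem \ref{thm:main}(1) settles $m=5$.
\end{proof}

Finally, the hypothesis on $K_\calA$ in Theorem \ref{thm:rational} cannot be dropped. The example is the extended MacLane arrangement, which was considered in \cite{Art,AFG}. We include a direct verification.

\begin{prop}\label{prop:example}
Let $\calA$ consist of the line at infinity and the eight affine lines
\[
(x^3-1)(y^3-1)(x^2+xy+y^2)=0.
\]
Let $\rho$ be the character of order three defined by $w^3=(x^3-1)/(y^3-1)$. Then $H^1(U,\rho)$ has dimension one and contains no nonzero pencil class.
\end{prop}

\begin{proof}
By the K\"unneth formula, $\rho$ has no first cohomology on $\{x^3\neq1\}\times\{y^3\neq1\}$. Hence $H^1(S)_\zeta=0$. The inner components are the line at infinity and the lines $y=\zeta^{\pm1}x$. They form a triangle with self-intersections $-1,-2,-2$. Any two of them form a negative definite chain, so an element of $W$ that vanishes over the third is zero. Thus $\dim H^1(U,\rho)\leq1$.

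For $j\in\ZZ/3$ put
\[
u_j=\frac{wy-\zeta^jx}{w-\zeta^j}=y+\zeta^j\,\frac{y-x}{w-\zeta^j}.
\]
These functions are regular on $X$, because $(x-y)/(w^3-1)=(y^3-1)/(x^2+xy+y^2)$. The identity $w^3y^3-x^3=w^3-1$ gives $u_0u_1u_2=1$, so they are units. Moreover $h^*u_j=u_{j-1}$.

Multiplying $u_j(w-\zeta^j)=wy-\zeta^jx$ by $\zeta^j$ and summing over $j$, we find
\[
w\sum_j\zeta^ju_j=\sum_j\zeta^{2j}u_j.
\]
The $u_j$ are not all equal, so these sums are nonzero. Hence $w$, and then $x$ and $y$, lie in $\CC(u_0,u_1)$. So $(u_0,u_1)\colon X\to(\CC^\times)^2$ is birational.

The classes $v_j=[d\log u_j]/2\pi\sqrt{-1}$ are integral and have sum zero. Consider $\xi=\sum_j\zeta^jv_j\in H^1(X)_\zeta$. If $\xi$ vanishes on a smooth connected curve in $X$, then so does $\overline\xi$, and so do all the $v_j$. The units $u_j$ are then constant on this curve. Only finitely many curves are contracted by a birational morphism of surfaces. Therefore $\xi$ is nonzero and is not a pencil class.
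\end{proof}

\end{document}
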